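\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.65cm,right=2.65cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
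\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\title[Universality of Vortex Reconnection]{Universality of Vortex Reconnection\\ in the 3D Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any smooth one-parameter family of vorticity fields on $\R^3$ or $\T^3$, we construct a global smooth solution to the unforced Navier--Stokes equations whose vorticity runs through the whole family, up to volume-preserving diffeomorphisms, a change of the time variable and an arbitrarily small error. The same holds for streamlines and stagnation points, and for magnetic lines in resistive magnetohydrodynamics.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S.intro}

A viscous incompressible fluid in three dimensions, with no external forces, obeys the Navier--Stokes equations
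\begin{equation}\label{NS}
\partial_t u+(u\cdot\nabla)u=-\nabla p+\nu\Delta u,\qquad \Div u=0.
\end{equation}
The viscosity $\nu>0$ is fixed, and the fluid fills $M=\R^3$ or $M=\T^3:=(\R/2\pi\mathbb Z)^3$. All our solutions are smooth, belong to every Sobolev space $H^k(M)$ and, on the torus, have zero mean.

This paper is about the \emph{vortex lines} of the fluid, which are the integral curves of the vorticity $\omega:=\curl u$ at a fixed time. For smooth inviscid flows, Helmholtz's theorem provides volume-preserving diffeomorphisms $\Phi_t$ such that
\begin{equation}\label{Helmholtz}
\Phi_t^*\omega(t)=\omega(0),
\end{equation}
where $\Phi^*X:=(D\Phi)^{-1}\,X\circ\Phi$. Hence the topology of the vortex lines never changes. With viscosity it can change, a phenomenon known as \emph{vortex reconnection}~\cite{KT,Mo}. The basic question is which changes are possible, and in which order.

The first rigorous examples are due to Enciso, Luc\`a and Peralta-Salas~\cite{ELP}. They construct solutions on $\T^3$ that have vortex lines and tubes of given knot types at some prescribed times and do not have them at others, as well as a vortex tube that breaks instantaneously. Ciampa and Luc\`a~\cite{CL} obtained finite-energy examples on $\R^3$, and there are counterparts for magnetic lines~\cite{CCL,LP}. These works detect reconnection by comparing the field at different times, and they do not prescribe how one configuration turns into the next. The process itself has been prescribed for objects that are zero sets: quantum vortices of the Gross--Pitaevskii equation~\cite{EP}, and stagnation points of two-dimensional flows. In the latter case, after the examples of Li and Sinai~\cite{LS} and Moffatt~\cite{Mo}, Benaroya, Enciso and Peralta-Salas~\cite{BEP} showed that stagnation points can split and merge along any finite set of spacetime curves, slightly deformed. The method of~\cite{BEP,EP} solves a Cauchy--Kovalevskaya problem near the prescribed set, and it controls the solution only in a thin neighborhood of that set.

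Our goal is to prescribe the evolution of the entire vorticity field, in the whole space and throughout a time interval. We show that, for any $\nu>0$, the right-hand side of~\eqref{Helmholtz} can be replaced by an essentially arbitrary path of fields.

Let us call a vector field \emph{exact} if it is the curl of a field in $C^\infty_c(M)$. Equivalently, it is smooth and divergence-free, and it has compact support (on $\R^3$) or zero mean (on $\T^3$). To measure errors, fix an integer $r\geq1$. Given an exact field $w$ and $\ep>0$, consider the compact sets
\[
M_\ep(w):=\{|w|\geq\ep\},\qquad M'_\ep(w):=\{|w|+|\det\nabla w|\geq\ep\},
\]
and let $\cN_\ep(w)$ be the set of smooth fields $Z$ such that
\begin{equation}\label{defN}
\|Z-w\|_{C^0(M)}<\ep,\qquad \|Z-w\|_{C^1(M'_\ep(w))}<\ep,\qquad \|Z-w\|_{C^r(M_\ep(w))}<\ep.
\end{equation}
Here $\|Z\|_{C^k(S)}:=\max_{j\leq k}\sup_S|\nabla^jZ|$. Thus $Z$ is uniformly close to $w$ everywhere, $C^1$-close away from the degenerate zeros of $w$, and $C^r$-close away from all its zeros.

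\begin{definition*}
A \emph{scenario} is a smooth family $w_\tau$, $\tau\in[0,1]$, of exact fields supported in a common compact set. A time-dependent field $X$ \emph{realizes} the scenario on $[0,T]$ with accuracy $\ep$ if
\[
\Phi_t^*X(t)\in\cN_\ep(w_{\tau(t)})\qquad\text{and}\qquad \int_M\dist(\Phi_t(x),x)\,dx<\ep\qquad\text{for all }t\in[0,T],
\]
for some increasing diffeomorphism $\tau:[0,T]\to[0,1]$ and some smooth family $\Phi_t$ of compactly supported, volume-preserving diffeomorphisms of $M$ isotopic to the identity.
\end{definition*}

A scenario does not have to solve any equation, and it need not be small or generic. Our main result is that all of them occur.

\begin{theorem}\label{T.main}
Fix $\nu>0$, $r\geq1$, $\ep>0$ and any scenario on $\R^3$ or $\T^3$. There is a global smooth solution to~\eqref{NS} whose vorticity realizes the scenario with accuracy~$\ep$ on some interval $[0,T]$, with $T<\ep$.

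Moreover, given any exact field $u_*$ and any $\alpha\in(0,\frac12)$, there is a smooth solution on some interval $[0,T]$ that has this property and satisfies $\|u(0)-u_*\|_{C^\alpha}+\|u(0)-u_*\|_{L^2}<\ep$.
\end{theorem}

It follows that every feature of $w_\tau$ that persists under perturbations of the form~\eqref{defN} is present in the fluid at the corresponding time. Examples are nondegenerate closed vortex lines, horseshoes, hyperbolic null points with transverse connections between them and, for large $r$, vortex tubes bounded by nondegenerate KAM tori. No amplitude factor is involved, so circulations are reproduced too. For instance, one can prescribe that a knotted tube of given circulation approaches itself, is cut and rejoined into two linked rings, and later becomes another knot, specifying the field at all the intermediate stages.

The same proof applies to the streamlines, and yields a three-dimensional counterpart of~\cite{BEP} in which the whole flow pattern is prescribed.

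\begin{theorem}\label{T.vel}
Fix $\nu>0$, $r\geq1$, $\ep>0$ and any scenario on $\R^3$ or $\T^3$. There is a global smooth solution to~\eqref{NS} whose velocity realizes the scenario with accuracy $\ep$ on some interval $[0,T]$, with $T<\ep$.
\end{theorem}

\begin{remark}
The zeros of a generic scenario on $\T^3$ form curves in $\T^3\times[0,1]$, and they are nondegenerate except at finitely many splitting and merging points. Fix any neighborhood of these points. For small $\ep$, the zeros of $\Phi_t^*u(t)$ outside it are just the prescribed ones, slightly displaced and with almost the same linearization. Inside it we only have $C^0$ control, so we do not exclude additional short-lived zeros there.
\end{remark}

\begin{remark}
The exponent $\frac12$ in Theorem~\ref{T.main} cannot be increased. On $\T^3$, the helicity $\int u\cdot\omega\,dx$ is continuous in $u\in C^\alpha$ for $\alpha>\frac12$. It is also continuous in $\omega\in C^0$, and invariant under $\omega\mapsto\Phi_0^*\omega$. So the last assertion fails for $\alpha>\frac12$ and small $\ep$ whenever $w_0$ and $\curl u_*$ have different helicities.
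\end{remark}

\begin{remark}
The realization is structurally stable, since it persists under perturbations of the initial datum that are small in a high Sobolev norm. On the other hand, the solutions are highly oscillatory and the derivatives of $\Phi_t$ are large. In contrast with~\cite{BEP,ELP}, we prescribe the order of the events but not the times at which they happen.
\end{remark}

We do not know whether $\tau$ can always be taken linear, or whether time derivatives can always be controlled. Both are possible for the following class of scenarios.

\begin{theorem}\label{T.linear}
Let $w_\tau=W+\nabla f_\tau\times\nabla\vp$, where $W$ is exact, $\vp$ is a smooth function, and $f_\tau$ is a smooth family of functions supported in a compact set on which $W\cdot\nabla\vp\neq0$. Fix $\nu$, $r$ and $\ep$ as before. For every small enough $T>0$ there are a smooth solution to~\eqref{NS} on $[0,T]$ and a smooth family of volume-preserving diffeomorphisms $\Lambda_\tau$, uniformly $\ep$-close to the identity, such that
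\[
\|\Lambda_\tau^*\,\omega(T\tau)-w_\tau\|_{C^r(M\times[0,1])}<\ep .
\]
The same is true with $u$ in place of $\omega$.
\end{theorem}

When $f_\tau$ is supported in a flow box inside a vortex tube, its effect is to compose the Poincar\'e map of the tube with an arbitrary family of compactly supported Hamiltonian diffeomorphisms. So the generic bifurcations of area-preserving maps all occur for vortex lines, with time as the unfolding parameter.

The mechanism behind these results is the following. Add to a given vorticity a helical ripple of wavelength $N^{-1}$ and amplitude $N^{1/2}$. The velocity changes only by $N^{-1/2}$, but the vortex lines become tightly coiled. When the coils are straightened by a diffeomorphism, a drift of order one remains, and this drift alters the topology. As viscosity erases the ripple, the drift changes in a way that we can program. A scenario is encoded in finitely many nested perturbations, which are erased one after another, the finest first. Ripples are of no use at the zeros of the field, which need a separate argument.

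Several ingredients have a history. The drift produced by fast oscillations is classical in ODE theory~\cite{KJ}, and a closely related effect of helical displacements appears in dynamo theory~\cite{So} and in Lagrangian mean theory~\cite{AM}. Widely separated frequencies that decay in turn are used in~\cite{ELP}. Oscillating volume-preserving diffeomorphisms are used in~\cite{EPP} to modify a field while keeping its topology. Near degenerate zeros we use Gromov's convex integration~\cite{EM}.

Section~\ref{S.main} derives the three theorems from two analytic propositions, which are proved in Sections~\ref{S.ripple} and~\ref{S.weak}, and from a lemma proved in Appendix~\ref{A.corr}. Section~\ref{S.MHD} deals with magnetic reconnection.

\section{Proof of the main theorem: Scenarios as chains of elementary moves}\label{S.main}

We treat the two cases $X=\omega$ and $X=u$ together. For an exact field $W$, let $u[W]$ be the velocity for which $X=W$. It is given by the Biot--Savart law in the first case, and it is $W$ itself in the second. Initial data will be compared in the norm
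\[
\|v\|_*:=\|v\|_{C^\alpha}+\|v\|_{L^2}\quad\text{if }X=\omega,\qquad\qquad
\|v\|_*:=\sup_{t>0}t^{3/8}\|e^{t\Delta}v\|_{L^{12}}\quad\text{if }X=u.
\]
The scaling $u\mapsto\nu u(x,\nu t)$ allows us to assume that $\nu=1$.

We use the following standard facts, see e.g.~\cite{Kato,LR}. Here $\PP$ is the Leray projector, and $u_0$ is divergence-free and belongs to all the spaces $H^k$.
\begin{itemize}
\item[(F1)] If $\|u_0\|_{L^\infty}\leq L$, the solution exists for $t\leq cL^{-2}$. On this interval $\|u(t)\|_{L^\infty}\leq2L$, $\|u(t)\|_{H^k}\leq C_k\|u_0\|_{H^k}$ and $t^{k/2}\|\nabla^ku(t)\|_{L^2}\leq C_k\|u_0\|_{L^2}$.
\item[(F2)] If a solution exists on $[0,T]$, so do those with nearby data in $H^k$, $k\geq3$, and they depend continuously on the data in $C([0,T],H^k)$.
\item[(F3)] For $t\leq1$, the derivatives of order $j$ of the kernel of $e^{t\Delta}\PP\Div$ are bounded by $C_j(|x|+\sqrt t)^{-4-j}$.
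\item[(F4)] The solution is global if $\sup_{t>0}t^{3/8}\|e^{t\Delta}u_0\|_{L^{12}}$ is small. This quantity is at most $C\|u_0\|_{L^3}$, so in both cases it suffices that $\|u_0\|_*$ be small.
\end{itemize}

It is clear from~\eqref{defN} that
\begin{equation}\label{nested}
\cN_{\ep/2}(w)\subset\cN_\ep(w')\quad\text{if }\|w-w'\|_{C^r(M)}\text{ is small enough},
\end{equation}
uniformly for $w$ in bounded subsets of $C^1$.

We start with two reductions. Put $u_*:=0$ if we are proving Theorem~\ref{T.vel} or the first part of Theorem~\ref{T.main}. First, extend the scenario to $\tau\in[1,2]$ by a straight segment, so that $u[w_2]=u_*$. Second, if $M=\R^3$, take an open ball $Q$ containing all the supports, and add to every $w_\tau$ the same small exact field, equal to a nonzero constant on $\overline Q$. This is harmless by~\eqref{nested}, and $u[w_2]$ stays as close to $u_*$ as we wish. If $M=\T^3$, set $Q:=\T^3$.

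From now on we work with
\[
\cX:=\{Z\text{ exact}: Z-w_0\in C^\infty_c(Q)\},
\]
endowed with the $C^\infty$ topology, and with the group $\cG$ of diffeomorphisms of Jacobian one that are compactly supported in $Q$. This group acts on $\cX$. The zeros in $Q$ of any field in $\cX$ form a compact set. For $\Theta\in\cG$ we write $|\Theta|:=\int_M\dist(\Theta(x),x)\,dx$. Since volume is preserved, $|\Theta\circ\Theta'|\leq|\Theta|+|\Theta'|$. We need one more known fact.
\begin{itemize}
\item[(F5)] Each exact $Z\in C^\infty_c(Q)$ is the curl of some $b\in C^\infty_c(Q)$ with $\|b\|_{H^{k+1}}\leq C_k\|Z\|_{H^k}$ for all $k$.
\end{itemize}
On the torus this is the Biot--Savart law, and on a ball it follows from the Bogovski\u\i-type operators of~\cite{CM}.

The proof has three parts:
\begin{enumerate}
\item We define a notion of reachability between fields, designed so that solutions can be concatenated.
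\item We show that three kinds of moves are allowed: isotopies, deformations that take place away from the zeros, and the removal of weakly small perturbations.
\item We combine these moves to connect nearby fields, and conclude by compactness.
\end{enumerate}

\subsection{Reachable fields}

The solution is built backwards, from the last stage to the first. Each stage must therefore end at a field that has already been distorted by the diffeomorphism $\Psi$ coming from the later stages. We have no control on the derivatives of $\Psi$, so we allow it to be arbitrary. Throughout, $\cO$ denotes a set of smooth fields that is open for the $C^r(M)$ norm.

\begin{definition*}
Let $\cA\subset\cX$ and $\beta\geq0$. A field $B\in\cX$ is \emph{reachable from $\cA$ within $\cO$ at cost $\beta$} if the following holds for every $\Psi\in\cG$, $\delta>0$ and $k\in\mathbb N$. There are a solution $u$ on an interval $[0,T]$, with $0<T<\delta$, and a continuous, piecewise smooth path $\Theta_t\in\cG$ with $\Theta_T=\id$, such that:
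\begin{itemize}
\item[\textbf{(A)}] The field $Z(t):=(\Psi\circ\Theta_t)^*X(t)$ lies in $\cO$ for all $t$, and $Z(0)\in\cA$.
\item[\textbf{(B)}] $\|u(T)-u[\Psi_*B]\|_{H^k}<\delta$ and $\|u(0)-u[\Psi_*B]\|_*<\delta$.
\item[\textbf{(C)}] $|\Theta_t|<\beta+\delta$ for all $t$.
\end{itemize}
\end{definition*}

\begin{lemma}\label{L.concat}
Suppose that $B$ is reachable from $\cA'$ within $\cO'$ at cost $\beta'$, and that each element of $\cA'$ is reachable from $\cA$ within $\cO$ at cost $\beta$. Then $B$ is reachable from $\cA$ within $\cO\cup\cO'$ at cost $\beta+\beta'$. One can arrange that $Z(t)\in\cO$ on $[0,t_1]$ and $Z(t)\in\cO'$ on $[t_1,T]$ for some $t_1\in(0,T)$. The analogous statement holds for any finite number of stages.
\end{lemma}

\begin{proof}
Given $\Psi,\delta,k$, take $u',T',\Theta'$ from the first hypothesis, with $\delta/2$ in place of $\delta$. Let $\Psi_1:=\Psi\circ\Theta'_0$ and $B_1:=Z'(0)\in\cA'$, so that $u'(0)=u[(\Psi_1)_*B_1]$. Apply the second hypothesis to $B_1$ and $\Psi_1$, with a small $\delta_1$ and $k_1:=k+r+3$. This gives a solution $u$ on $[0,t_1]$ and a path $\Theta''$.

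By (F2), if $\delta_1$ is small, $u$ extends to $[0,t_1+T']$ and $u(t_1+\cdot)$ is as close as we wish to $u'$ in $C([0,T'],H^{k_1})$. Set $\Theta_t:=\Theta'_0\circ\Theta''_t$ for $t\leq t_1$ and $\Theta_t:=\Theta'_{t-t_1}$ afterwards. The path $Z'$ is a compact subset of the open set $\cO'$, so \textbf{(A)} holds in the stated form. Conditions \textbf{(B)} and \textbf{(C)} follow from the triangle inequality. For more stages, iterate.
\end{proof}

When $\cO$ is understood, we write $A\rightsquigarrow A'$ if, for each neighborhood $\cA$ of $A$ in $\cX$, all the fields in some neighborhood of $A'$ are reachable from $\cA$ within $\cO$ at zero cost. By Lemma~\ref{L.concat}, this relation is transitive.

\subsection{The three moves}

The first move involves no dynamics, and it is the only one that has a cost.

\begin{lemma}\label{L.gauge}
Let $G_\lambda$ be the flow of a divergence-free field $\xi\in C^\infty_c(Q)$, and let $A\in\cX$ satisfy $G_\lambda^*A\in\cO$ for $\lambda\in[0,1]$. For each neighborhood $\cA$ of $A$, all the fields $B$ near $G_1^*A$ are reachable from $\cA$ within $\cO$ at cost $\|\xi\|_{L^1}$.
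\end{lemma}

\begin{proof}
Take the solution with datum $u[\Psi_*B]$, a very small $T$, and $\Theta_t:=G_{t/T-1}$. Then $Z(0)=G_{-1}^*B$, the field $Z(t)$ is close to $G_{t/T}^*A$, and $|\Theta_t|\leq\|\xi\|_{L^1}$.
\end{proof}

The second move rests on the following result, which describes the decay of a ripple. It is proved in Section~\ref{S.ripple}.

\begin{proposition}\label{P.ripple}
Let $W$ be exact, let $\vp$ be a smooth function, and let $K$ be a compact set on which $W\cdot\nabla\vp\neq0$. Take $F\in C^\infty_c(\operatorname{int}K\times[0,\infty))$, $k\in\mathbb N$ and $\delta>0$. For every large enough real number $N$, setting $s_N:=(\log N)^2$, there are a solution $u$ on $[0,s_N/N^2]$ and a smooth family $\Lambda_s$, $s\in[0,s_N]$, of volume-preserving diffeomorphisms supported in $K$ such that:
\begin{enumerate}
\item $\|\Lambda_s^*X(s/N^2)-W-\nabla F(\cdot,s)\times\nabla\vp\|_{C^k(M\times[0,s_N])}<\delta$.
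\item The field $X(0)-W$ is exact and supported in $K$. Furthermore, $\|u(0)-u[W]\|_*<\delta$ and $\|u(s_N/N^2)-u[W]\|_{H^k}<\delta$.
\item $\dist(\Lambda_s(x),x)<\delta$ for all $x$ and $s$, and $\Lambda_{s_N}=\id$.
\end{enumerate}
\end{proposition}

It is essential that the phase $\vp$ need not be linear, because this makes the hypothesis invariant under $\cG$.

\begin{lemma}\label{L.path}
Let $A\in\cX$, let $U\subset Q$ be open and let $\Sigma\subset U$ be finite. Let $a_\lambda$, $\lambda\in[0,1]$, be a smooth family of fields supported in a compact subset of $U$, with $a_0=0$ and with $\curl a_\lambda=0$ on a fixed neighborhood of $\Sigma$. If the fields $A_\lambda:=A+\curl a_\lambda$ lie in $\cO$ and have no zeros in $U\setminus\Sigma$, then $A\rightsquigarrow A_1$.
\end{lemma}

\begin{proof}
We first show that $A\rightsquigarrow A':=A+\nabla f\times\nabla\vp$ whenever $f\in C^\infty_c(Q)$, $A\cdot\nabla\vp\neq0$ on $\supp f$, and the segment from $A$ to $A'$ lies in $\cO$. Fix an open neighborhood $\cA$ of $A$. If $B$ is near $A'$, then $B\cdot\nabla\vp\neq0$ on $\supp f$, the field $B-\nabla f\times\nabla\vp$ is in $\cA$, and the segment joining it to $B$ lies in $\cO$. For any $\Psi\in\cG$ we have
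\[
\Psi_*(\nabla f\times\nabla\vp)=\nabla(f\circ\Psi^{-1})\times\nabla(\vp\circ\Psi^{-1}).
\]
Take $g\in C^\infty_c([0,\infty))$ with $0\leq g\leq1$ and $g(0)=1$. Apply Proposition~\ref{P.ripple} to the field $\Psi_*B$, the phase $\vp\circ\Psi^{-1}$ and the function $F:=-g(s)\,f\circ\Psi^{-1}$, with $K\subset Q$. Set $\Theta_t:=\Psi^{-1}\circ\Lambda_{N^2t}\circ\Psi$. As $\Psi$ is fixed, we can make $\Theta_t$ uniformly close to the identity, and $Z(t)$ close to $B-g(N^2t)\nabla f\times\nabla\vp$ in any $C^k$ norm. Conditions \textbf{(A)}--\textbf{(C)} follow.

Now consider the general case. Near each point of $\Sigma$, the field $a_\lambda$ is the gradient of a function depending smoothly on $\lambda$. Cutting these functions off and subtracting their gradients, we may assume that all the $a_\lambda$ are supported in a compact set $S\subset U\setminus\Sigma$.

Fix $\lambda$. Since $A_\lambda$ does not vanish on $S$, we can cover $S$ by finitely many small balls in $Q$ so that, on the closure of the $i$th ball, $A_\lambda\cdot e_{ij}>0$ for some basis $e_{i1},e_{i2},e_{i3}$ of $\R^3$. Let $\vp_{ij}$ be a function with gradient $e_{ij}$ on that ball. Using a fixed partition of unity, write
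\[
a_{\lambda''}-a_{\lambda'}=\sum_{i,j}f_{ij}\nabla\vp_{ij},
\]
where $f_{ij}$ is supported in the $i$th ball and tends to zero in $C^\infty$ as $\lambda',\lambda''\to\lambda$. Add the curls of these terms to $A_{\lambda'}$ one at a time. All the intermediate fields are close to $A_\lambda$, so each addition is of the type considered above. Hence $A_{\lambda'}\rightsquigarrow A_{\lambda''}$ for all $\lambda',\lambda''$ near $\lambda$, and the lemma follows from the compactness of $[0,1]$.
\end{proof}

The third move uses that viscosity quickly erases a bounded perturbation that is weakly small. The bounds that hold meanwhile do not depend on $\Psi$. The proof is given in Section~\ref{S.weak}.

\begin{proposition}\label{P.weak}
Let $l\in\{0,1\}$, $\eta>0$ and $B\in\cX$, and let $S\subset Q$ and $S'\subset M$ be disjoint compact sets. Let $Y_n$ be exact fields supported in $S$, with $\|Y_n\|_{C^l(M)}\leq\eta$ and $Y_n\to0$ as distributions. Suppose that $\cO$ contains all the smooth fields $Z$ with
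\[
\|Z-B\|_{C^l(M)}\leq2\eta\qquad\text{and}\qquad\|Z-B\|_{C^r(S')}\leq\eta .
\]
Then $B$ is reachable from $\{B+Y_n:n\in\mathbb N\}$ within $\cO$ at zero cost.
\end{proposition}

Only the third move can create or destroy zeros. To prepare for it, we use that a small field can be deformed, without changing its zeros, until it is weakly close to another small field. This is proved in Appendix~\ref{A.corr}.

\begin{lemma}\label{L.corr}
There is an absolute constant $C_0$ with the following property. Let $A$ be a smooth field with finitely many zeros in an open set $\Omega\subset M$, and let $b\in C^\infty_c(\Omega)$ be a vector field. Suppose that $|A|\leq\delta$ and $|\nabla b|\leq\delta$ in $\Omega$. For each $n\in\mathbb N$ there is a smooth family of fields $a^n_\lambda$, $\lambda\in[0,1]$, supported in a compact subset of $\Omega$, such that:
\begin{enumerate}
\item $a^n_0=0$ and $\|a^n_1-b\|_{C^0}<1/n$.
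\item $\curl a^n_\lambda=0$ on a neighborhood of the zeros of $A$ in $\Omega$ that does not depend on $\lambda$, and $A+\curl a^n_\lambda$ has no other zeros in $\Omega$.
\item $|\curl a^n_\lambda|\leq C_0\delta$.
\end{enumerate}
\end{lemma}

\subsection{Connecting nearby fields}

\begin{proposition}\label{P.local}
Let $w\in\cX$ and $\ep,\gamma>0$. There is a neighborhood $\cV$ of $w$ in $\cX$ with the following property. If $A\in\cV$ has finitely many zeros in $Q$ and $\cA$ is any neighborhood of $A$, then every $B\in\cV$ is reachable from $\cA$ within $\cO:=\cN_\ep(w)$ at cost $\gamma\|A-B\|_{C^0}$.
\end{proposition}

\begin{proof}
Let $z_1,\dots,z_p$ be the zeros of $w$ in $Q$ at which $|\det\nabla w|\geq\ep$. They are isolated, so the remaining zeros in $Q$ form a compact set $\Sigma_0$. Put $\delta:=\ep/(8C_0+24)$, and choose an open set $\Omega\supset\Sigma_0$, relatively compact in $Q$, such that $|w|<\delta$ on $\overline\Omega$ and
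\begin{equation}\label{disj0}
\overline\Omega\cap M'_\ep(w)=\emptyset .
\end{equation}
Let $D_i$ be the ball of center $z_i$ and small radius $\rho$. We may assume that the sets $\overline{D_i}\subset Q$ are disjoint from each other and from $\overline\Omega$, and that
\begin{equation}\label{disj1}
\overline{D_i}\cap M_\ep(w)=\emptyset .
\end{equation}
There is a constant $c>0$, independent of the small number $\rho$, such that each field $Z$ close enough to $w$ in $C^1$ has a unique zero $z_i^Z$ in $D_i$, which is close to $z_i$, and
\begin{equation}\label{lower}
|Z(x)|\geq c\,|x-z_i^Z|\quad\text{in }D_i.
\end{equation}
Take $\chi_0\in C^\infty_c(\Omega)$ equal to $1$ near $\Sigma_0$, and $\chi_i\in C^\infty_c(D_i)$ equal to $1$ near $z_i$, with $|\nabla\chi_i|\leq C/\rho$. In what follows, $o(1)$ stands for a quantity that tends to zero as $A,B\to w$ in $C^\infty$, with all these choices fixed. The neighborhood $\cV$ is defined by requiring finitely many such quantities to be small.

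\subsubsection*{Step 1: Moving the nondegenerate zeros}
Let $d_i:=z_i^A-z_i^B$, so that $|d_i|\leq\|A-B\|_{C^0}/c$ by~\eqref{lower}. The field
\[
\xi:=\frac12\sum_{i=1}^p\curl\big(\chi_i\,d_i\times(x-z_i)\big)
\]
equals $d_i$ near $z_i$ and is $o(1)$ in $C^\infty$. Moreover $\|\xi\|_{L^1}\leq Cp\rho^3\|A-B\|_{C^0}/c$, and we fix $\rho$ so that $Cp\rho^3/c\leq\gamma$. The time-one flow $G_1$ of $\xi$ maps $z_i^B$ to $z_i^A$. Hence $A_1:=G_1^*A=w+o(1)$ vanishes at each $z_i^B$. By Lemma~\ref{L.gauge}, all the fields near $A_1$ are reachable from $\cA$ at cost $\gamma\|A-B\|_{C^0}$.

\subsubsection*{Step 2: The region without zeros}
By (F5), $B-A_1=\curl b$ with $b\in C^\infty_c(Q)$ and $b=o(1)$ in $C^\infty$. Write
\[
b=b'+b_0+b_1+\dots+b_p,\qquad b_i:=\chi_ib .
\]
The field $b'$ is supported in a fixed open subset of $Q$ on which $|w|$ is bounded below. Lemma~\ref{L.path}, applied to $a_\lambda:=\lambda b'$, gives
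\[
A_1\rightsquigarrow A_2:=A_1+\curl b'=w+o(1).
\]
The field $A_2$ still vanishes at $z_i^B$. Its zeros in $\Omega$ lie near $\Sigma_0$, where $A_2=A$, so there are finitely many of them.

\subsubsection*{Step 3: The degenerate zeros}
Apply Lemma~\ref{L.corr} to $A_2$ and $b_0$ in $\Omega$. The fields $A_2+\curl a^n_\lambda$ belong to $\cO$, because by~\eqref{disj0} only their $C^0$ norm matters in $\Omega$. By Lemma~\ref{L.path},
\[
A_2\rightsquigarrow A_{3,n}:=A_2+\curl a^n_1=A_2+\curl b_0+Y_n,\qquad Y_n:=\curl(a^n_1-b_0).
\]
The fields $Y_n$ are supported in $\Omega$, are bounded by $\ep/8$, and tend to zero as distributions.

\subsubsection*{Step 4: The linear parts at the nondegenerate zeros}
For $1\leq i\leq p$ we have $\curl b_i=B-A_1=0$ at $z_i^B$, so $\nabla b_i$ is symmetric at this point. Hence there is a quadratic polynomial $\pi_i$ such that
\[
|\nabla^j(b_i-\nabla\pi_i)|\leq o(1)\,|x-z_i^B|^{2-j}\quad\text{in }D_i,\qquad j=0,1,2.
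\]
Fix $\chi\in C^\infty_c(\R^3)$ equal to $1$ near the origin, and define, for large $m$,
\[
Y'_m:=-\sum_{i=1}^p\curl\Big(\chi\big(m(x-z_i^B)\big)\,(b_i-\nabla\pi_i)\Big).
\]
Then $\|Y'_m\|_{C^1}=o(1)$ uniformly in $m$, and $Y'_m\to0$ uniformly as $m\to\infty$. The field $\sum_{i\geq1}\curl b_i+Y'_m$ has a potential compactly supported in $\bigcup D_i$, vanishes near each $z_i^B$, and is $o(1)$ in $C^1$. In particular, it is bounded by $o(1)|x-z_i^B|$ in $D_i$. So adding $\lambda$ times this field to $A_{3,n}$, with $\lambda\in[0,1]$, creates no zeros, by~\eqref{lower} applied to $A_2$. The resulting fields lie in $\cO$ by~\eqref{disj1}. Lemma~\ref{L.path} then gives
\[
A_{3,n}\rightsquigarrow B+Y_n+Y'_m .
\]

\subsubsection*{Step 5: Conclusion}
We have shown that all the fields $B+Y_n+Y'_m$ are reachable from $\cA$ within $\cO$ at cost $\gamma\|A-B\|_{C^0}$. We now use Proposition~\ref{P.weak} twice, with $\eta:=\ep/8$, together with Lemma~\ref{L.concat}. First fix $n$ and take $l=1$, the sequence $Y'_m$, $S=\bigcup\overline{D_i}$ and $S'=M_\ep(w)$. This shows that $B+Y_n$ is reachable at the same cost. Then take $l=0$, the sequence $Y_n$, $S=\overline\Omega$ and $S'=M'_\ep(w)$. This shows that so is $B$.
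\end{proof}

\subsection{Proof of Theorems~\ref{T.main} and~\ref{T.vel}}

Let $L$ be the length of the path $w_\tau$, $\tau\in[0,2]$, in the $C^0$ norm, and set $\gamma:=\ep/(2L+2)$. For each $\sigma\in[0,2]$, let $\cV_\sigma$ be an open neighborhood of $w_\sigma$ as in Proposition~\ref{P.local}, with $\ep/4$ in place of $\ep$. By~\eqref{nested}, we may assume that $\cN_{\ep/4}(w_\sigma)\subset\cN_{\ep/2}(w')$ for all $w'\in\cV_\sigma$. By compactness, there are a partition $0=\tau_0<\dots<\tau_m=2$ containing the point $1$ and numbers $\sigma_j$ such that $w_\tau\in\cV_{\sigma_j}$ for $\tau\in[\tau_{j-1},\tau_j]$.

The fields with finitely many zeros in $Q$ are dense in $\cX$. This follows from the parametric transversality theorem, since on any compact subset of $Q$ finitely many exact fields in $C^\infty_c(Q)$ span $\R^3$ at every point. Choose such fields $A_j$ very close to $w_{\tau_j}$ for $j<m$, and put $A_m:=w_2$. Take small neighborhoods $\cA_j$ of $A_j$. By Proposition~\ref{P.local}, each element of $\cA_j$ is reachable from $\cA_{j-1}$ within $\cN_{\ep/4}(w_{\sigma_j})$ at cost
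\[
\gamma\big(\|w_{\tau_j}-w_{\tau_{j-1}}\|_{C^0}+1/m\big).
\]
These costs add up to at most $\ep/2$.

Apply Lemma~\ref{L.concat} to $B=w_2$, with $\Psi=\id$ and a small $\delta$. We obtain times $0=t_0<\dots<t_m<\delta$, a solution $u$ with $\|u(0)-u[w_2]\|_*<\delta$, and a path $\Phi_t\in\cG$ ending at the identity, such that $|\Phi_t|<\ep$ and
\[
\Phi_t^*X(t)\in\cN_{\ep/2}(w_\tau)\qquad\text{for all }t\in[t_{j-1},t_j]\text{ and }\tau\in[\tau_{j-1},\tau_j].
\]
Let $\tau(t)$ be the piecewise linear function with $\tau(t_j)=\tau_j$, and define $T$ by $\tau(T)=1$. Approximate $\tau|_{[0,T]}$ by a diffeomorphism onto $[0,1]$, and reparametrize the path $\Phi_t$ slightly near its corners to make it smooth. Since we have a margin of $\ep/2$, the field $X$ realizes the scenario on $[0,T]$ with accuracy $\ep$. Finally, $\|u(0)-u_*\|_*$ is as small as we wish, so for $u_*=0$ the solution is global by (F4).\qed

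\subsection{Proof of Theorem~\ref{T.linear}}

Extend $F(x,s):=f_s(x)$ to a smooth, compactly supported function on $M\times[0,\infty)$, with spatial support in the set $\{W\cdot\nabla\vp\neq0\}$. It then suffices to apply Proposition~\ref{P.ripple} with $N:=T^{-1/2}$.\qed

\section{Proof of Proposition~\ref{P.ripple}}\label{S.ripple}

We first choose the ripple, then expand the corresponding solution to arbitrarily high order, and finally remove the oscillations by a change of variables. We may assume that $\vp$ has compact support. Set
\[
h:=N^{-1/2},\qquad s:=N^2t,\qquad \mu:=W\cdot\nabla\vp,\qquad q:=|\nabla\vp|^2 .
\]
The functions $\mu$ and $q$ do not vanish on $K$.

A \emph{mean profile} is a smooth function of $(x,s)\in M\times[0,\infty)$ such that the $L^2(M)$ norm of each of its derivatives grows at most polynomially in $s$. A \emph{wave profile} is a real finite sum
\[
\sum_{\kappa\in\R\setminus\{0\}}c_\kappa(x,s)\,e^{i\kappa\theta},
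\]
where $c_\kappa$ is smooth, vanishes for $x\notin K$, and each of its derivatives decays exponentially as $s\to\infty$. Profiles can be scalar or vector-valued. The operator $\partial_\theta$ is invertible on wave profiles. The product of a mean profile and a wave profile is a wave profile, and the product of two wave profiles is the sum of one profile of each kind.

An \emph{expansion of order $j$}, denoted by $O_j$, is a finite sum $\sum_{i\geq j}h^i(\overline V_i+\widetilde V_i)$, where $\overline V_i$ is a mean profile and $\widetilde V_i$ is a wave profile. Bars and tildes will always denote mean and wave parts. An expansion becomes a function of $(x,s)$ when we set $\theta=N\vp(x)$. Accordingly, on expansions we define
\[
\nabla:=\nabla_x+h^{-2}\nabla\vp\,\partial_\theta ,
\]
and identities between expansions are meant term by term in $h$. For $s\leq s_N$, the derivatives up to order $k$ of an expansion of order $j$ are bounded in $L^2\cap L^\infty$ by
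\begin{equation}\label{size}
Ch^{j-2k}(\log N)^C .
\end{equation}
For $s\in[s_N-1,s_N]$, each derivative of its wave part is smaller than any power of $h$.

A vector wave profile $V$ is \emph{tangential} if $V\cdot\nabla\vp=0$. In this case $\cI V:=-q^{-1}\nabla\vp\times\partial_\theta^{-1}V$ is tangential and satisfies $\nabla\vp\times\partial_\theta\cI V=V$. Hence
\[
\langle V\rangle:=h^2\curl(\cI V)=V+h^2\curl_x(\cI V)
\]
is a divergence-free expansion with leading term $V$.

\subsection{Part I: Choice of the ripple}

We use a tangential wave profile of the form
\begin{equation}\label{ripple}
H:=\sum_je^{-\kappa_j^2qs}\big(a_j(x)\cos\kappa_j\theta+b_j(x)\sin\kappa_j\theta\big),
\end{equation}
with finitely many distinct frequencies $\kappa_j>0$. It solves $\partial_sH=q\,\partial_\theta^2H$. Let $\Xi:=\mu^{-1}\partial_\theta^{-1}H$. As $a_j$ and $b_j$ are orthogonal to $\nabla\vp$, the formula
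\begin{equation}\label{drift}
\frac12\,\overline{H\times\Xi}=-\sum_j\frac{e^{-2\kappa_j^2qs}}{2\mu\kappa_j}\,a_j\times b_j=:F'\,\nabla\vp
\end{equation}
defines a scalar function $F'(x,s)$.

\begin{lemma}\label{L.density}
One can choose $H$ so that $\|F'-F\|_{C^{k+1}(M\times[0,\infty))}$ is arbitrarily small.
\end{lemma}

\begin{proof}
In terms of $y:=e^{-2q(x)s}$, we can write $F=y\,G(x,y)$, where $G$ is smooth on $M\times[0,1]$ and vanishes near $y=0$. The Bernstein polynomials of $G$ in the variable $y$ converge to it with all their derivatives. Since the derivatives of $(x,s)\mapsto y$ are bounded on $K\times[0,\infty)$, we can approximate $F$ by a finite sum $\sum_{n\geq1}F_n(x)e^{-2nqs}$ with $F_n\in C^\infty_c(\operatorname{int}K)$.

Take $\chi\in C^\infty_c(\operatorname{int}K)$ equal to $1$ on the supports of the $F_n$. Let $v_i:=\nabla\vp\times e_i$, where $e_1,e_2,e_3$ is the standard basis, so that $\sum_i|v_i|^2=2q$. For $j=(n,i)$, set
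\[
a_j:=-\mu\kappa_jq^{-1}F_n\,v_i,\qquad b_j:=\chi\,\nabla\vp\times v_i .
\]
Since $v_i\times(\nabla\vp\times v_i)=|v_i|^2\nabla\vp$, Equation~\eqref{drift} gives
\[
F'=\sum_{n,i}\frac{|v_i|^2}{2q}\,F_n\,e^{-2\kappa_{(n,i)}^2qs}.
\]
It remains to choose distinct numbers $\kappa_{(n,i)}$ close enough to $\sqrt n$.
\end{proof}

We fix such an $H$, which does not depend on $N$. It is enough to prove the proposition with $F'$ in place of $F$.

\subsection{Part II: Expansion of the solution}

Define
\[
u^0:=W+h^{-1}\langle H\rangle\quad\text{if }X=u,\qquad\qquad u^0:=u[W]+h\langle\cI H\rangle\quad\text{if }X=\omega,
\]
and let $u$ be the solution with initial datum $u^0|_{s=0}$. Clearly $X(0)-W$ is exact and supported in $K$. If $X=\omega$, then $\|u(0)-u[W]\|_*\leq Ch^{1-2\alpha}$. If $X=u$, then $u(0)-W=h\curl(\cI H)$, so
\[
\|u(0)-W\|_*\leq C\sup_{t>0}t^{3/8}\min\{h^{-1},h\,t^{-1/2}\}\leq Ch^{1/2}.
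\]
In both cases this norm tends to zero. Since $\|u(0)\|_{L^\infty}\leq Ch^{-1}$, the solution exists for $t\leq ch^2$ by (F1). For large $N$ this covers the range $s\leq s_N$.

\begin{lemma}\label{L.WKB}
For each $k'\in\mathbb N$ there is a divergence-free expansion $u^{\rm a}$, with mean part $u[W]+O_1$, such that the derivatives of $u-u^{\rm a}$ in $(x,s)$ up to order $k'$ are $O(h^{k'})$ in $L^2\cap L^\infty$, uniformly for $s\leq s_N$. The corresponding field $X^{\rm a}$ (that is, $u^{\rm a}$ or $\curl u^{\rm a}$) has the form
\begin{equation}\label{Xa}
X^{\rm a}=W+h^{-1}\langle H\rangle+R,\qquad R=O_1 .
\end{equation}
\end{lemma}

\begin{proof}
In the variable $s$, the equations say that
\[
\cE(u):=\partial_su-h^4\Delta u+h^4(u\cdot\nabla)u
\]
is a gradient. On expansions, the operator $h^4\Delta-q\,\partial_\theta^2$ raises the order by two, and
\begin{equation}\label{nonlin}
h^4(v\cdot\nabla)v'=h^4(v\cdot\nabla_x)v'+h^2(v\cdot\nabla\vp)\,\partial_\theta v' .
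\end{equation}
The profiles $H$ and $\cI H$ are tangential and are annihilated by $\partial_s-q\,\partial_\theta^2$. In particular $u^0\cdot\nabla\vp=O_0$, and we find that $\cE(u^0)=O_{j_0}$, with $j_0=1$ if $X=u$ and $j_0=3$ if $X=\omega$.

Suppose that $v$ is a divergence-free expansion of order $-1$ such that, modulo gradients,
\[
\cE(v)=h^j(\overline E+\widetilde E)+O_{j+1}\qquad\text{for some }j\geq j_0.
\]
For a scalar wave profile $\pi$ we have $\pi\nabla\vp=\nabla(h^2\partial_\theta^{-1}\pi)+O_2$. So we may assume that $\widetilde E$ is tangential, and also that $\overline E=\PP\overline E$. Solve
\[
\partial_sV-q\,\partial_\theta^2V=-\widetilde E,\qquad V|_{s=0}=0,
\]
frequency by frequency. Since $\kappa^2q$ is bounded below on $K$ for each of the finitely many frequencies involved, $V$ is a tangential wave profile. Now set
\[
v':=v+h^j\langle V\rangle-h^j\int_0^s\overline E\,ds' .
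\]
By~\eqref{nonlin}, the new nonlinear terms have order $2-1+j$. Hence $\cE(v')=O_{j+1}$ modulo gradients, and $v'=v$ at $s=0$.

Starting from $u^0$, we thus obtain for any $J$ an expansion $u^{\rm a}=u^0+O_{j_0}$ with the same initial datum as $u$ and with $\cE(u^{\rm a})=O_J$ modulo gradients. Its mean part is $u[W]+O_1$. Equation~\eqref{Xa} is obvious if $X=u$. If $X=\omega$, it holds because the curl lowers the order by at most two.

By~\eqref{size}, $h^4\|\nabla u^{\rm a}\|_{L^\infty}\leq Ch(\log N)^C$. The energy estimate for the difference is therefore
\[
\frac d{ds}\|u-u^{\rm a}\|_{L^2}\leq C(\log N)^C\big(h\,\|u-u^{\rm a}\|_{L^2}+h^J\big),
\]
and it gives $\|u-u^{\rm a}\|_{L^2}\leq Ch^{J-1}$ for $s\leq s_N$. On the other hand, each derivative in $(x,s)$ of $u$ and of $u^{\rm a}$ is bounded in $L^2$ by a power of $h^{-1}$ whose exponent does not depend on $J$. For $u$ this follows from (F1) and the equation, and for $u^{\rm a}$ from~\eqref{size}. Interpolating between these bounds on the slabs $M\times[s,s+1]$, using the Sobolev embedding and taking $J$ large, we obtain the lemma.
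\end{proof}

At $s=s_N$ the wave part of $u^{\rm a}$ is negligible and its mean part tends to $u[W]$ in every $H^k$. This completes the proof of item (2) of the proposition.

\subsection{Part III: Straightening the coils}

For divergence-free fields, we write
\[
\ad_\xi Y=[\xi,Y]:=(\xi\cdot\nabla)Y-(Y\cdot\nabla)\xi=\curl(Y\times\xi).
\]
Let us say that a vector expansion $Y$ has \emph{weight} $j$ if $Y=O_j$ and $Y\cdot\nabla\vp=O_{j+2}$. This means that the coefficients of the operator
\begin{equation}\label{lift}
Y\cdot\nabla=Y\cdot\nabla_x+h^{-2}(Y\cdot\nabla\vp)\,\partial_\theta
\end{equation}
have order $j$. We will use three rules.
\begin{itemize}
\item Weights add under brackets, because $[\xi,Y]\cdot\nabla$ is the commutator of $\xi\cdot\nabla$ and $Y\cdot\nabla$.
\item Every expansion of order $j$ has weight $j-2$.
\item A divergence-free expansion of order $j$ with no mean part has weight $j$, because $\partial_\theta(Y\cdot\nabla\vp)=-h^2\Div_xY$. In particular, its leading profile is tangential.
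\end{itemize}

\subsubsection*{Step 1: Flows and their Lie series}
Let $\xi=h^j\langle V\rangle$, where $j\geq1$ and $V$ is tangential. For fixed $s$, let $G_\lambda$ be the flow of $\xi$ on $M$. It preserves volume and is supported in $K$. It is also the restriction to the invariant graph $\{\theta=N\vp(x)\}$ of the flow of the vector field $\xi\cdot\nabla$ on $M\times\R$. By~\eqref{lift}, this last field is $O(h)$ together with all its derivatives in $(x,\theta,s)$. Hence, for $|\lambda|\leq1$, the map $G_\lambda$ is uniformly $O(h)$-close to the identity and its derivatives of order $i$ are $O(N^i)$. So $G_\lambda^*$ multiplies the $C^k(M\times[0,s_N])$ norm by at most $CN^{C(k)}$, where the exponent depends only on $k$.

If $Y$ is an expansion of weight $-2$, Taylor's formula gives
\begin{equation}\label{Lie}
G_1^*Y=\sum_{i<n}\frac{\ad_\xi^iY}{i!}+\int_0^1\frac{(1-\lambda)^{n-1}}{(n-1)!}\,G_\lambda^*\ad_\xi^nY\,d\lambda .
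\end{equation}
Since $\ad_\xi^nY=O_{n-2}$, the $C^k$ norm of the integral is smaller than any given power of $h$ if $n$ is large.

We are going to apply $2k+2$ such flows in succession. Take $k'$ in Lemma~\ref{L.WKB} and $n$ in~\eqref{Lie} large enough, depending only on $k$. Then the error $X-X^{\rm a}$ and all the integral remainders are still $O(h)$ in $C^k$ after being pulled back by these flows. It is therefore enough to compute with the truncated series, which are divergence-free expansions.

\subsubsection*{Step 2: The first flow}
Take $\xi:=h\langle\Xi\rangle$, which has weight $1$, and abbreviate $H_h:=h^{-1}\langle H\rangle$, which has weight $-1$. Since $\mu\,\partial_\theta\Xi=H$, we have
\[
[\xi,W]=-H_h+R',
\]
where $R'=O_1$ is divergence-free and has no mean part. So $R'$ has weight $1$. In~\eqref{Xa}, the mean part $\overline R$ has weight $-1$ and the wave part $\widetilde R$ has weight $1$. The rules above then give
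\begin{align*}
X^{\rm a}+\ad_\xi X^{\rm a}&=W+[\xi,H_h]+[\xi,\overline R]+O_1,\\
\ad_\xi^2X^{\rm a}&=-[\xi,H_h]+O_1,\\
\ad_\xi^iX^{\rm a}&=O_1\qquad\text{for }i\geq3 .
\end{align*}
Hence the transformed field is
\[
W+\tfrac12[\xi,H_h]+[\xi,\overline R]+O_1,
\]
which has order $0$. The term $[\xi,\overline R]$ has no mean part, while $[\xi,H_h]=\curl(\langle H\rangle\times\langle\Xi\rangle)$. By~\eqref{drift}, the mean part of the transformed field is
\begin{equation}\label{mean}
W+\nabla F'\times\nabla\vp+O_1 .
\end{equation}

\subsubsection*{Step 3: The remaining flows}
Suppose that $Y$ is a divergence-free expansion whose mean part has the form~\eqref{mean} and whose wave part is $\widetilde Y=h^jV+O_{j+1}$, with $j\geq0$. Then $V$ is tangential, and we take
\[
\xi:=h^{j+2}\langle\mu^{-1}\partial_\theta^{-1}V\rangle .
\]
The drift $\nabla F'\times\nabla\vp$ is orthogonal to $\nabla\vp$, so $\overline Y\cdot\nabla\vp=\mu+O_1$ and $[\xi,\overline Y]=-h^jV+O_{j+1}$. The terms $[\xi,\widetilde Y]$ and $\ad_\xi^iY$, $i\geq2$, have weight $2j+2\geq j+1$. Thus the transformed field still has a mean part of the form~\eqref{mean}, and its wave part has order $j+1$.

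We do this for $j=0,1,\dots,2k$, and let $\Lambda_s$ be the composition of the $2k+2$ time-one maps. The final wave part has order $2k+1$, so~\eqref{size} yields
\[
\|\Lambda_s^*X-W-\nabla F'\times\nabla\vp\|_{C^k(M\times[0,s_N])}\leq Ch(\log N)^C .
\]
Moreover, $\Lambda_s$ is uniformly $O(h)$-close to the identity. Lastly, multiply all the generators $\xi$ by a cutoff function of $s-s_N$ that equals $1$ for $s\leq s_N-1$ and vanishes at $s_N$. On $[s_N-1,s_N]$ the generators and their derivatives are smaller than any power of $h$, so the estimates are not affected, and now $\Lambda_{s_N}=\id$. Items (1) and (3) follow.\qed

\section{Proof of Proposition~\ref{P.weak}}\label{S.weak}

Fix $\Psi$, $\delta$ and $k$, and set $W:=\Psi_*B$ and $V_n:=\Psi_*Y_n$. The fields $V_n$ are exact, supported in $\Psi(S)$ and bounded in $C^l$, and they tend to zero as distributions. Let $u_n$ and $u$ be the solutions with data $u[W+V_n]$ and $u[W]$. The data are bounded in $L^2\cap C^l$. By (F1), all these solutions exist on a common interval $[0,t_0]$, with $t_0\leq1$, and are bounded there in $L^2\cap L^\infty$.

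We will check Conditions \textbf{(A)}--\textbf{(C)} for $u_n$ with $\Theta_t:=\id$, by taking first $T$ small and then $n$ large. Condition \textbf{(C)} is trivial. Constants may depend on $\Psi$, but not on $n$.

\subsubsection*{Step 1: The initial and final times}
The Fourier transforms of $V_n$ are uniformly bounded and tend to zero pointwise. Hence $e^{t\Delta}V_n\to0$ in every $H^j$, locally uniformly for $t>0$, and $V_n\to0$ in $\dot H^{-1}$.

If $X=\omega$, this says that $u[V_n]\to0$ in $L^2$. As $u[V_n]$ is bounded in $C^{1/2}$, we get $\|u[V_n]\|_*\to0$. If $X=u$, the same conclusion holds because $t^{3/8}\|e^{t\Delta}V_n\|_{L^{12}}\leq C\min\{t^{3/8},t^{-1/4}\}$.

Next, Duhamel's formula gives
\[
\|u_n(t)-u(t)\|_{L^2}\leq\|e^{t\Delta}u[V_n]\|_{L^2}+C\int_0^t(t-t')^{-1/2}\|u_n(t')-u(t')\|_{L^2}\,dt' .
\]
By Fatou's lemma, the bounded function $g(t):=\limsup_n\|u_n(t)-u(t)\|_{L^2}$ satisfies, for $t>0$, the same inequality without the first term. So $g(t)=0$ for $t>0$. By the smoothing estimate in (F1) and interpolation, $u_n(T)\to u(T)$ in $H^k$ for each $T\in(0,t_0]$. Since $u(T)\to u[W]$ in $H^k$ as $T\to0$, Condition \textbf{(B)} follows.

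\subsubsection*{Step 2: The $C^l$ bound}
By (F3), the operators $e^{t\Delta}\PP\Div$ have norm $O(t^{-1/2})$ on $C^l$, and so do the operators $e^{t\Delta}\curl$. Duhamel's formula and Gr\"onwall's inequality show that $u_n$ is bounded in $C^l$ on $[0,t_0]$. If $X=\omega$, the same argument applied to $\partial_t\omega=\Delta\omega+\curl(u\times\omega)$ shows that $\omega_n$ is bounded in $C^l$ too. In both cases,
\begin{equation}\label{linear}
\|X_n(t)-W-e^{t\Delta}V_n\|_{C^l(M)}\leq C\sqrt t .
\end{equation}
Let $\Gamma_t$ be the heat kernel. Since $\Psi$ preserves volume,
\[
(\Psi^*e^{t\Delta}V_n)(x)=\int_M\Gamma_t\big(\Psi(x)-\Psi(y)\big)\,D\Psi(x)^{-1}D\Psi(y)\,Y_n(y)\,dy .
\]
The kernel is positive and has integral one, and the matrix $D\Psi(x)^{-1}D\Psi(y)$ differs from the identity by at most $C\dist(\Psi(x),\Psi(y))$. Therefore
\[
\|\Psi^*e^{t\Delta}V_n\|_{C^0}\leq(1+C\sqrt t)\,\|Y_n\|_{C^0}.
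\]
For $l=1$ we use that $\nabla(\Psi^*V)=D\Psi^{-1}\,(\nabla V\circ\Psi)\,D\Psi+O(\|V\|_{C^0})$ for any field $V$. Applying this to $V_n$ and to $e^{t\Delta}V_n$, and arguing in the same way, we find
\[
\|\nabla(\Psi^*e^{t\Delta}V_n)\|_{C^0}\leq(1+C\sqrt t)\,\|\nabla Y_n\|_{C^0}+C\|Y_n\|_{C^0}.
\]
In this case $\|Y_n\|_{C^0}\to0$ by the Arzel\`a--Ascoli theorem. Together with~\eqref{linear}, these bounds give $\|\Psi^*X_n(t)-B\|_{C^l(M)}\leq2\eta$ for all $t\leq T$, provided that $T$ is small and $n$ is large.

\subsubsection*{Step 3: The $C^r$ bound}
Let $U:=M\setminus\Psi(S)$. The data $u_n(0)$ are bounded in $C^j_{\rm loc}(U)$ for every $j$, because the Biot--Savart kernel is smooth off the diagonal. We claim that the same holds for $u_n(t)$, uniformly for $t\leq t_0$.

Suppose that $u_n$ is uniformly bounded in $C^a_{\rm loc}(U)$ for some $a\in\{0,\frac12,1,\dots\}$, which is true for $a=0$. Given a compact set in $U$, take $\chi\in C^\infty_c(U)$ equal to $1$ near it, and split $u_n\otimes u_n$ in Duhamel's formula using $\chi$ and $1-\chi$. The second part contributes a term that is bounded in every $C^j$ on the compact set, by (F3). So does $e^{t\Delta}u_n(0)$. For the first part, (F3) and the fact that the kernel has zero integral give
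\[
\|e^{t\Delta}\PP\Div(\chi\,u_n\otimes u_n)\|_{C^{a+1/2}}\leq Ct^{-3/4}\|\chi\,u_n\otimes u_n\|_{C^a},
\]
which is integrable in time. So $u_n$ is uniformly bounded in $C^{a+1/2}_{\rm loc}(U)$, and the claim follows by induction.

On a compact neighborhood of $\Psi(S')$ in $U$, the field $X_n(t)-W$ is thus bounded in $C^{r+1}$. By~\eqref{linear}, it is also $O(\sqrt t)$ in $C^0$. By interpolation, $\|\Psi^*X_n(t)-B\|_{C^r(S')}\leq\eta$ for all small $t$, uniformly in $n$. Hence $\Psi^*X_n(t)\in\cO$ for $t\leq T$. As $\Psi^*X_n(0)=B+Y_n$, Condition \textbf{(A)} holds.\qed

\section{The Case of Magnetic Reconnection}\label{S.MHD}

A viscous, resistive conducting fluid is described by the magnetohydrodynamic equations
\begin{equation}\label{MHD}
\begin{aligned}
\partial_tu+(u\cdot\nabla)u-(\mathbf b\cdot\nabla)\mathbf b&=-\nabla p+\nu\Delta u,\\
\partial_t\mathbf b+(u\cdot\nabla)\mathbf b-(\mathbf b\cdot\nabla)u&=\nu'\Delta\mathbf b,\qquad\qquad\Div u=\Div\mathbf b=0 .
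\end{aligned}
\end{equation}
For $\nu'=0$, the magnetic field $\mathbf b$ satisfies the analogue of~\eqref{Helmholtz}. For $\nu'>0$, its lines are as flexible as vortex lines.

\begin{theorem}\label{T.MHD}
Fix $\nu,\nu'>0$, $r\geq1$, $\ep>0$ and any scenario on $\R^3$ or $\T^3$. There is a global smooth solution to~\eqref{MHD}, with $u(0)=0$, whose magnetic field realizes the scenario with accuracy $\ep$ on some interval $[0,T]$, with $T<\ep$.
\end{theorem}

\begin{proof}
Rescale so that $\nu'=1$. We repeat the proof of Theorem~\ref{T.vel} with the pair $(u,\mathbf b)$ in place of the velocity, with $X:=\mathbf b$, and with $(0,W)$ in place of $u[W]$. In the definition of reachability we add the requirement $u(0)=0$. Then the initial state is determined by $X(0)$, as Lemma~\ref{L.concat} requires. The data used in the three moves satisfy this requirement.

After applying $\PP$, the system~\eqref{MHD} consists of two heat equations whose sources are sums of terms $\PP\Div(v\otimes v')$, with $v,v'\in\{u,\mathbf b\}$. This is the only structure used in (F1)--(F4) and, for $X=u$, in Section~\ref{S.weak}.

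The one remaining place where the equations appear is Lemma~\ref{L.WKB}. We start from the expansion $(0,W+h^{-1}\langle H\rangle)$. By~\eqref{nonlin}, the residuals of both equations are $O_1$. We correct both at each step, modulo gradients, using the operator $\partial_s-\nu q\,\partial_\theta^2$ for the first one. It remains to check the energy estimate for the difference $(v,\mathbf c)$ between the exact and the approximate solution. Gradients do not contribute, since $v$ and $\mathbf c$ are divergence-free. The nonlinear terms in which the difference is differentiated drop out, because the transport terms integrate to zero and
\[
\int_M\big((\mathbf b\cdot\nabla)\mathbf c\cdot v+(\mathbf b\cdot\nabla)v\cdot\mathbf c\big)\,dx=0.
\]
The other terms are estimated as before. So~\eqref{Xa} and the error bound hold, and the rest of the proof is unchanged.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{L.corr}}\label{A.corr}

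We use convex integration in the three coordinate directions, as in~\cite{EM}, with explicit loops that keep track of the size of the field.

The average of $e^{i\varrho\sin\theta}$ over $\theta\in[0,2\pi]$ is the Bessel function $J_0(\varrho)$. As $\varrho$ goes from $0$ to the first zero of $J_0$, the function $1/J_0(\varrho)$ increases from $1$ to $\infty$. Hence there is a smooth function $\varrho(z)$ of $z\in\mathbb C$, with values in this interval and vanishing near $z=0$, such that $|z|<1/J_0(\varrho(z))\leq1+|z|$. The loops
\[
E(z,\theta):=z+\frac{e^{i\varrho(z)\sin\theta}}{J_0(\varrho(z))}
\]
depend smoothly on $z$, have average $1+z$, and satisfy
\begin{equation}\label{loops}
E(0,\theta)=1,\qquad 0<|E(z,\theta)|\leq1+2|z| .
\end{equation}

In what follows, $C$ denotes absolute constants. Near each zero $x_0$ of $A$ in $\Omega$, replace $b$ by $b-\chi((x-x_0)/\rho)\,(b-b(x_0))$, where $\chi$ is a fixed cutoff equal to $1$ near the origin. For small $\rho$ this changes $b$ by less than $1/(2n)$, and we still have $|\nabla b|\leq C\delta$. So we may assume that $A$ does not vanish on the compact set $S:=\supp\nabla b\subset\Omega$.

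We now construct smooth fields $a^{(i)}(x,\lambda)$ for $i=0,1,2,3$, starting with $a^{(0)}:=\lambda b$. Setting
\[
Z^{(i)}:=A+\sum_{j\leq i}e_j\times\partial_ja^{(i)},
\]
we require that:
\begin{itemize}
\item $a^{(i)}-\lambda b$ is supported in $S$, vanishes for $\lambda=0$, and is as small as we wish in $C^0$.
\item $Z^{(i)}$ does not vanish on $S\times[0,1]$, and $|Z^{(i)}|\leq C\delta$ in $\Omega$.
\item $|\partial_ja^{(i)}|\leq C\delta$ for $j>i$.
\end{itemize}
These properties hold for $i=0$. Since $Z^{(3)}=A+\curl a^{(3)}$, the lemma will follow by taking $a^n_\lambda:=a^{(3)}$.

Suppose that $a^{(i-1)}$ has been constructed. Identify the plane $e_i^\perp$ with $\mathbb C$, and write
\[
Z^{(i-1)}=\sigma e_i+\zeta,\qquad v:=e_i\times\partial_ia^{(i-1)},\qquad\text{with }\sigma\in\R\text{ and }\zeta,v\in\mathbb C .
\]
On the compact subset of $S\times[0,1]$ where $\sigma=0$ we have $\zeta\neq0$. Let $\psi(x,\lambda)$ be a smooth function with values in $[0,1]$ that equals $1$ on this set and is compactly supported in $\{\zeta\neq0\}$. Define
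\[
\gamma(x,\lambda,\theta):=\zeta\,E(\psi v/\zeta,\theta)+(1-\psi)\,v,
\]
where $\psi v/\zeta$ is extended by zero. The average of $\gamma$ in $\theta$ is $\zeta+v$. By~\eqref{loops}, we have $|\gamma|\leq|\zeta|+2|v|\leq C\delta$, and $\gamma=\zeta$ wherever $v=0$. Furthermore, $\sigma e_i+\gamma$ never vanishes for $x\in S$, since at the points where $\sigma=0$ we have $\gamma=\zeta E\neq0$.

The function
\[
P(x,\lambda,\theta):=-e_i\times\int_0^\theta\big(\gamma(x,\lambda,\theta')-\zeta-v\big)\,d\theta'
\]
is $2\pi$-periodic in $\theta$. It vanishes wherever $v$ does, in particular for $x\notin S$ and for $\lambda=0$. For a large integer $m$, set
\[
a^{(i)}:=a^{(i-1)}+m^{-1}P(x,\lambda,mx_i).
\]
Then $a^{(i)}-a^{(i-1)}$ and its derivatives $\partial_j$ with $j\neq i$ are $O(1/m)$. Since $e_i\times\partial_\theta P=\gamma-\zeta-v$, we obtain
\[
Z^{(i)}=\sigma e_i+\gamma(x,\lambda,mx_i)+O(1/m).
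\]
By compactness, $|\sigma e_i+\gamma|$ is bounded below for $x\in S$. So the three properties hold for large $m$, which completes the induction.\qed

\end{document}
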